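\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\vac}{\mathbf 1}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lie}{\mathit{Lie}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Growth and the Virasoro field]{Growth of simple vertex algebras and existence of the Virasoro field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two statements about vertex algebras that are not assumed to contain a Virasoro field. First, the Lie conformal algebra underlying a noncommutative simple vertex algebra grows at least like $e^{c\sqrt n}$. This order of growth is optimal, and it shows that simple vertex algebras of finite Gelfand--Kirillov dimension are commutative. Second, every rational, $C_2$-cofinite, positively graded vertex algebra contains a Virasoro field generating its translations and its grading, and so is a vertex operator algebra.
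\end{abstract}

\maketitle

\section{Introduction}

Vertex algebras \cite{Bo} describe the operator product expansion of chiral quantum fields, and Lie conformal algebras \cite{K} describe its singular part. The axioms do not ask for a stress tensor. Most of the structure theory adds one by hand: it deals with \emph{vertex operator algebras}, in which translations and dilations are generated by a Virasoro field. One would like to know what is lost by this restriction. Are there small simple vertex algebras without a Virasoro field? Are there rational ones?

The first question comes from D'Andrea \cite{D1}. He proved that the Lie conformal algebra $V^\Lie$ underlying a noncommutative simple vertex algebra $V$ is simple modulo its centre. He then proposed to search for new simple vertex algebras among the Lie conformal algebras of polynomial growth or finite Gelfand--Kirillov dimension, for which classification results exist \cite{Xu,Ze}. A Virasoro field is incompatible with such slow growth, so any example would be of a new kind. The case settled so far is that of finitely generated $\C[\partial]$-modules. There \cite{D2} shows, by means of the classification \cite{DK}, that simple even vertex algebras are commutative.

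We answer the question in general. \emph{If $V$ is a noncommutative simple vertex superalgebra, then $V^\Lie$ has a finitely generated subalgebra of growth at least $e^{c\sqrt n}$} (Theorem~\ref{gap}). No grading or finiteness assumption is made, and no classification is used. The Heisenberg vertex algebra shows that the order of growth is optimal. We also prove that for every simple self-contragredient vertex operator algebra of CFT type, rational or not, the sequence $n^{-1/2}\log\dim V_{\le n}$ tends to its supremum (Corollary~\ref{limit}).

The second question has a negative answer as well. \emph{A positively graded vertex algebra which is rational and $C_2$-cofinite contains a conformal vector} (Theorem~\ref{noether}). Thus the Virasoro axiom of rational conformal field theory follows from the other axioms. Neither unitarity nor M\"obius symmetry is assumed. There are M\"obius covariant chiral theories with no stress tensor (see \cite{CW} for the operator algebraic setting), and we know of no earlier result deriving a stress tensor from rationality.

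The tool for the first theorem is a many-point form of the Wick formula of \cite{D1}. In a product of $k$ fields, commutators can alter one factor while leaving the others alone, at the price of a polynomial whose degree is linear in $k$. Separating two factors is the idea behind \cite[Lemma 4.1]{D1}. The linear independence that results is a quantitative relative of nondegeneracy in the sense of Etingof and Kazhdan \cite{EK}, proved for simple vertex operator algebras by Li \cite{Li1}.

The tool for the second theorem is Zhu's theory of trace functions \cite{Zh}. Modular invariance is not available without a Virasoro field. In its place we use the algebraic independence of the Eisenstein series $E_4$ and $E_6$. It implies that the vacuum module survives a small change in the length of the circle, and the conformal vector is read off from this deformation.

\section{Vertex algebras}

We follow the conventions of \cite{K}. A vertex algebra $V$ over $\C$ has fields $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$, vacuum $\vac$ and translation operator $T$. We use skew-commutativity, $Y(a,z)b=e^{zT}Y(b,-z)a$, and the commutator formula
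\begin{equation}\label{comm}
[b_{(m)},Y(a,z)]=\sum_{n\ge0}\binom mn z^{m-n}\,Y(b_{(n)}a,z).
\end{equation}
An \emph{ideal} is a subspace stable under $T$ and all $a_{(n)}$. The algebra $V$ is \emph{simple} if its only ideals are $0$ and $V$, and \emph{commutative} if $a_{(n)}=0$ for all $a$ and all $n\ge0$. Until the end of Section~\ref{secgrowth}, superalgebras are allowed. Elements are then taken of definite parity, and the resulting signs play no role.

Let $z_1,\dots,z_k$ be variables. Put $z_0=0$ and $\Delta=\prod_{0\le i<j\le k}(z_i-z_j)$. For $a_0,\dots,a_k\in V$ and $N$ large, the series $\Delta^NY(a_1,z_1)\cdots Y(a_k,z_k)a_0$ lies in $V[[z]]=V[[z_1,\dots,z_k]]$. Dividing by $\Delta^N$ gives an element
\[
\langle a_0,a_1,\dots,a_k\rangle\in V[[z]][\Delta^{-1}],
\]
and we say that $a_i$ \emph{sits at} $z_i$. The following properties are standard consequences of locality and associativity \cite{K,LL}.
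\begin{itemize}
\item The expression is symmetric in the pairs $(a_i,z_i)$, $i\ge1$. Its pole along $z_i=z_j$ has order at most $N$ if $a_{i\,(n)}a_j=0$ for all $n\ge N$.
\item For $i\ge1$, the operator $\partial/\partial z_i$ replaces $a_i$ by $Ta_i$, and an entry $a_i=\vac$ may be omitted.
\item The Laurent expansion in $z_j-z_i$ is obtained by omitting $a_j$ and replacing $a_i$ by $Y(a_j,z_j-z_i)a_i$.
\end{itemize}

\begin{defn}
A \emph{grading} of $V$ is a decomposition $V=\bigoplus_{n\in\Z}V_n$ with $\vac\in V_0$ and $a_{(j)}V_n\subset V_{h+n-j-1}$ for $a\in V_h$. We call $V$ \emph{positively graded}, or of CFT type, if moreover it is purely even, each $V_n$ is finite-dimensional, $V_0=\C\vac$, and $V_n=0$ for $n<0$.
\end{defn}

Let $V$ be positively graded. We write $H$ for the grading operator, so that $[H,T]=T$ and $[H,Y(a,z)]=(z\partial_z+h)Y(a,z)$ for $a\in V_h$. We denote by $\varphi_0:V\to\C$ the coefficient of $\vac$ in the component of degree zero. A \emph{conformal vector} is an element $\omega\in V_2$ whose modes $L_n=\omega_{(n+1)}$ satisfy the Virasoro relations, with $L_{-1}=T$ and $L_0=H$.

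\begin{defn}
A positively graded vertex algebra is \emph{$C_2$-cofinite} if the span $C_2(V)$ of all $a_{(-2)}b$ has finite codimension. It is \emph{rational} if every $\N$-graded module is a direct sum of simple $\N$-graded modules.
\end{defn}

These are the usual definitions, and they do not mention a conformal vector. Modules are not required to carry a translation operator.

\section{Conformal algebras and their growth}

The products $a_{(n)}b$ with $n\ge0$, together with $\partial=T$, make $V$ into a Lie conformal algebra $V^\Lie$, with $[a_\lambda b]=\sum_n\lambda^na_{(n)}b/n!$. For subspaces $A,B$, let $[A,B]$ be the span of these products with $a\in A$ and $b\in B$. An element $e$ is \emph{central} if $[V,e]=0$.

\begin{defn}
For a finite-dimensional subspace $S\subset V$, put
\[
R_1(S)=\C[T]S,\qquad R_n(S)=R_{n-1}(S)+\sum_{i+j=n}[R_i(S),R_j(S)].
\]
These are finitely generated $\C[T]$-modules. The \emph{growth function} of $S$ is the rank $\rk R_n(S)$. The \emph{Gelfand--Kirillov dimension} of $V^\Lie$ is the supremum over $S$ of $\limsup_n\log(1+\rk R_n(S))/\log n$.
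\end{defn}

\begin{lemma}\label{central}
If $e\in V$ is not central, then it is not $\C[T]$-torsion, and it lies in $(T-\xi)V$ for only finitely many $\xi\in\C$.
\end{lemma}
\begin{proof}
Choose $x$ with $[x_\lambda e]\neq0$. The map $v\mapsto[x_\lambda v]$ intertwines $T$ with $T+\lambda$, and $V[\lambda]=\bigoplus_j(T+\lambda)^jV$ is a free $\C[T+\lambda]$-module.
\end{proof}

We use simplicity only through the following consequence of D'Andrea's theorem.

\begin{lemma}\label{span}
Let $V$ be simple and noncommutative. Then $[V,V]=V$. If $e$ is not central, then $V$ is spanned by the elements $T^i(x_{(n)}e)$ with $x\in V$ and $i,n\ge0$.
\end{lemma}
\begin{proof}
By \cite[Theorem 5.1]{D1}, $[U,V]$ is an ideal of $V$ for every subspace $U$. Hence $[\C e,V]=V$. Now apply skew-commutativity.
\end{proof}

\section{A many-point Wick formula}

For a polynomial $f(w)$ with coefficients in $\C[z]$, write $b(f)=\Res_wf(w)Y(b,w)$. This is a $\C[z]$-linear combination of the operators $b_{(n)}$, $n\ge0$. Formula \eqref{comm} gives
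\begin{equation}\label{wick}
b(f)\langle a_0,\dots,a_k\rangle=\sum_{i=0}^k\sum_{n\ge0}\pm\frac{f^{(n)}(z_i)}{n!}\,\langle a_0,\dots,b_{(n)}a_i,\dots,a_k\rangle .
\end{equation}
For $k=1$, the generating series $f=e^{\lambda w}$ gives the Wick formula of \cite{D1}. Put $\delta_i=\prod_{j\ne i}(z_i-z_j)$, where $0\le j\le k$.

\begin{lemma}\label{separate}
Let $0\le i\le k$ and $0\le n<N$. There is a polynomial $f_{i,n}\in\C[z][w]$, of degree less than $N(k+1)$ in $w$, such that
\[
b(f_{i,n})\langle a_0,\dots,a_k\rangle=\pm\delta_i^{2N}\langle a_0,\dots,b_{(n)}a_i,\dots,a_k\rangle
\]
whenever $b_{(m)}a_j=0$ for all $j$ and all $m\ge N$.
\end{lemma}
\begin{proof}
Let $g(w)=\prod_{j\ne i}(w-z_j)$. Let $h$ be the Taylor polynomial of degree less than $N$ of $\delta_i^{2N}(w-z_i)^ng(w)^{-N}$ at $w=z_i$. Its coefficients are polynomials in $z$, because $g(z_i)=\delta_i$. Use \eqref{wick} with $f_{i,n}=g^Nh$.
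\end{proof}

From now until the end of the proof of Theorem~\ref{gap}, let $V$ be simple and noncommutative. We fix some data. Since $[V,V]=V$, there are $a,b\in V$ and $j\ge0$ such that
\[
e=b_{(j)}a
\]
is not central. Take $j$ maximal for this pair $a,b$. By Lemma~\ref{span}, there are a finite set $\Sigma\subset V$ and an integer $I$ such that
\begin{equation}\label{express}
\vac,\ a\ \in\ \operatorname{span}\{T^i(x_{(n)}e):x\in\Sigma,\ n\ge0,\ 0\le i\le I\}.
\end{equation}
Choose $N_0$ with $b_{(n)}a=0$ for $n\ge N_0$. Then choose $N\ge N_0$ such that $x_{(n)}y=0$ whenever
\[
n\ge N,\qquad x\in\Sigma\cup\{a,b\},\qquad y\in\{b,e,a,Ta,\dots,T^{N_0}a\}.
\]
Finally, put
\[
G(u)=u^NY(a,u)b=\sum_{s\ge0}G_su^s,\qquad X_k=\langle b,\underbrace{a,\dots,a}_k\rangle .
\]
The next statement says that brackets alone can lengthen a product of fields.

\begin{prop}\label{addpoint}
Let $k\ge1$, and let $p$ be a product of factors of $\Delta$, repetitions allowed, with $pX_k\in V[[z]]$. Adjoin the point $z_{k+1}=z_k+u$, and form $\delta_k,\delta_{k+1}$ with respect to $z_0,\dots,z_{k+1}$. For $c\in\{\vac,a\}$, the expression
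\[
p\,\delta_k^{3N+I}\delta_{k+1}^N\,\langle b,a,\dots,a,c,a\rangle,
\]
in which $c$ sits at $z_k$, is a finite sum of terms
\[
\mathcal D\bigl(x_{(n)}\,G(u)_{(n')}\,(pX_k)\bigr),\qquad x\in\Sigma,\quad n,n'\ge0 .
\]
Here each $\mathcal D$ is a differential operator in $z_1,\dots,z_k,u$ of order at most $I$, with polynomial coefficients. In particular, the expression is a formal power series.
\end{prop}
\begin{proof}
Let $F$ be obtained from $X_k$ by placing a further $a$ at $w+u$ and a further $b$ at $w$. Put
\[
f_0(w)=\prod_{0\le i<k}(w-z_i)^N\prod_{0\le i\le k}(w+u-z_i)^N,\qquad f(w)=(w-z_k)^jf_0(w).
\]
By associativity, $u^NF$ and $Y(G(u),w)X_k$ become the same formal power series in $z,u,w$ after multiplication by $\Delta^Nf_0(w)(w-z_k)^N$. Therefore
\[
G(u)(f)\,X_k=\Res_{w=z_k}u^Nf(w)F .
\]
To compute this residue, replace the entry $a$ at $z_k$ and the entry $b$ at $w$ by $Y(b,w-z_k)a$ at $z_k$. Also replace the entry $a$ at $w+u$ by $e^{(w-z_k)T}a$ at $z_{k+1}$. Only the products $b_{(m)}a$ with $m\ge j$ contribute. Since $u^Nf_0(z_k)=\pm\delta_k^N\delta_{k+1}^N$, the contribution of $m=j$ is
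\[
\pm\delta_k^N\delta_{k+1}^N\langle b,a,\dots,a,e,a\rangle .
\]
In every other term a central element sits at $z_k$, by maximality of $j$, and some $T^ia$ with $i<N_0$ sits at $z_{k+1}$.

Apply $x(f_{k,n})$ with $x\in\Sigma$ and $n<N$, using Lemma~\ref{separate} for the points $z_0,\dots,z_{k+1}$. The other terms are killed. After multiplying by $p$ we obtain
\[
\pm q\,\langle b,a,\dots,a,x_{(n)}e,a\rangle,\qquad q=p\,\delta_k^{3N}\delta_{k+1}^N .
\]
Let $\partial_k$ be the derivative in $z_k$ at fixed $z_{k+1}$. Since $q$ is a product of differences of the points, the operator $\delta_k^Iq\,\partial_k^i\,q^{-1}$ has polynomial coefficients for $i\le I$. It replaces $x_{(n)}e$ by $T^i(x_{(n)}e)$ and $q$ by $\delta_k^Iq$. Now use \eqref{express}.
\end{proof}

\section{A growth argument}\label{secgrowth}

Put $K=4N+I$ and $l=K+I+1$. Let $S$ be the span of $\Sigma$ and $G_0,\dots,G_{2l}$, and write $R_n=R_n(S)$.

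\begin{lemma}\label{length}
For each $k\ge1$ there is a product $p_k$ of $O(k^2)$ factors of $\Delta$ such that $p_kX_k\in V[[z]]$, and such that the coefficients of total degree $n$ of $p_kX_k$ lie in $R_{2n+(2I+2)k}$.
\end{lemma}
\begin{proof}
We first show that $G_m\in R_{2m+1}$ for all $m$. This is clear for $m\le2l$. Apply Proposition~\ref{addpoint} with $k=1$, $p=z_1^N$ and $c=\vac$. Then $pX_1=G(z_1)$, and
\[
(z_1u)^K\,G(z_1+u)
\]
is a sum of terms $\mathcal D(x_{(n)}G(u)_{(n')}G(z_1))$. For $m>2l$, the coefficient of $z_1^{m-l+K}u^{l+K}$ in this series is $\binom mlG_m$. As $\mathcal D$ has order at most $I$, the element $G_m$ is a combination of elements $x_{(n)}(G_s)_{(n')}G_r$ with $r\le m-1$ and $s<2l$. The claim follows by induction.

Now put $p_1=z_1^N$ and $p_{k+1}=p_k\delta_k^{3N+I}\delta_{k+1}^N$. We have just proved the case $k=1$. By Proposition~\ref{addpoint} with $c=a$, a coefficient of degree $n$ of $p_{k+1}X_{k+1}$ lies in a sum of spaces $[S,[G_s,y]]$, where $y$ is a coefficient of degree $r$ of $p_kX_k$ and $r+s\le n+I$. The induction is completed by the inequality
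\[
1+(2s+1)+2r+(2I+2)k\le 2n+(2I+2)(k+1).\qedhere
\]
\end{proof}

\begin{thm}\label{gap}
Let $V$ be a simple noncommutative vertex superalgebra. There are a finite-dimensional subspace $S\subset V$ and a constant $c>0$ such that
\[
\rk R_n(S)\ge e^{c\sqrt n}\qquad\text{for all large }n .
\]
\end{thm}
\begin{proof}
Fix $k\ge1$ and work with the points $z_0=0,z_1,\dots,z_{2k}$. For each $k$-element subset $A\subset\{1,\dots,2k\}$, let $\Phi_A\in V[[z]]$ be the series $p_kX_k$ written in the variables $z_i$, $i\in A$. We regard $\vac$ as sitting at the points $z_i$ with $i\geq 1$, $i\notin A$. Put
\[
P_A=\prod_{i\in A}b(f_{i,j}).
\]
By Lemma~\ref{separate}, $P_A\Phi_B=0$ for $A\ne B$, since some factor of $P_A$ acts on a vacuum. Up to sign, $P_A\Phi_A$ is obtained from $\Phi_A$ by replacing the entry $a$ at each $z_i$, $i\in A$, by $e$, and multiplying by $\prod_{i\in A}\delta_i^{2N}$.

We claim that $P_A\Phi_A$ has a noncentral coefficient of degree at most $m$, where $m=O(k^2)$ does not depend on $A$. As at the end of the proof of Proposition~\ref{addpoint}, a sum of operators $\mathcal D\,x_{(n)}$ of order at most $I$ turns the entry $e$ at $z_i$ into $\vac$ and multiplies the series by $\delta_i^{2N+I}$. Doing this for each $i\in A$ transforms $P_A\Phi_A$ into $qb$, where $q$ is a nonzero homogeneous polynomial of degree $O(k^2)$. Put $m=\deg q+kI$. If all coefficients of $P_A\Phi_A$ of degree at most $m$ were central, the first operators $x_{(n)}$ would kill them. The final result would then have no terms of degree at most $m-kI=\deg q$, which is false. This proves the claim.

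Substitute $z_i=t\alpha_i$ with general $\alpha_i\in\C$. Each $P_A\Phi_A\in V[[t]]$ still has a noncentral coefficient $e_A$ of degree at most $m$. By Lemma~\ref{central}, there is $\xi\in\C$ such that no $e_A$ lies in $(T-\xi)V$. Choose a linear form $\eta$ on $V$ which vanishes on $(T-\xi)V$ and at none of the $e_A$.

The operator $P_A$ is a $\C[t]$-linear combination of products $b_{(n_1)}\cdots b_{(n_k)}$ with $n_i\ge0$ and $\sum n_i\le J$, where $J=kN(2k+1)$. Since $[T,b_{(n)}]=-nb_{(n-1)}$, such a product is killed by $(\operatorname{ad}T)^{J+1}$. Hence it maps $(T-\xi)^{J+1}V$ into $(T-\xi)V$. It also kills torsion elements, by Lemma~\ref{central}.

Let $n=2m+(2I+2)k$, and let $U$ be the quotient of $R_n$ by the sum of its torsion and $(T-\xi)^{J+1}R_n$. Then $\dim U=(J+1)\rk R_n$. With $\Lambda=\C[t]/(t^{m+1})$, the forms $\eta\circ P_A$ define a $\Lambda$-linear map
\[
U\otimes\Lambda\longrightarrow\Lambda^{\binom{2k}k}.
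\]
By Lemma~\ref{length}, each $\Phi_A$ defines an element of $U\otimes\Lambda$. Its image is nonzero in the coordinate $A$ and zero in all the others. So the socle of the image of the map has dimension $\binom{2k}k$. A finitely generated $\Lambda$-module is a direct sum of cyclic ones, so its minimal number of generators equals the dimension of its socle. We conclude that
\[
(J+1)\rk R_n\ge\binom{2k}k .
\]
Since $n$ and $J$ are $O(k^2)$ and $\rk R_n$ is nondecreasing in $n$, the theorem follows.
\end{proof}

\begin{cor}
Let $V$ be a simple vertex superalgebra. Suppose that $V^\Lie$ has finite Gelfand--Kirillov dimension, or that $V$ has a grading with $\dim V_n$ bounded by a polynomial in $|n|$. Then $V$ is commutative. It is thus a supercommutative algebra with a derivation $T$ and no nontrivial $T$-stable ideal.
\end{cor}
\begin{proof}
Only the graded case needs comment. We may take $S$ graded. The $\C[T]$-module $R_n(S)$ is generated by the elements $s_{1\,(m_1)}\cdots s_{r\,(m_r)}s_0$ with $r<n$, $m_i\ge0$ and $s_i\in S$ homogeneous. They are coefficients in an expansion of $\langle s_0,\dots,s_r\rangle$, whose denominator has degree $O(n^2)$. So they vanish unless $\sum m_i=O(n^2)$, and their degrees are $O(n^2)$ in absolute value. Hence $\rk R_n(S)$ is polynomially bounded.
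\end{proof}

\begin{rem}
The order of growth in Theorem~\ref{gap} cannot be improved. In a positively graded $V$ with $S\subset V_{\le h}$, one has $\rk R_n(S)\le\dim V_{\le hn}$. For the Heisenberg vertex algebra this is $e^{O(\sqrt n)}$.
\end{rem}

\section{The growth constant}

For positively graded algebras, a count of zeros and poles gives a more precise estimate. Let $d(h)$ be the rank of the bilinear form $(a,b)\mapsto\varphi_0(Y(a,1)b)$ on $V_{\le h}$.

\begin{prop}\label{fekete}
If $V$ is positively graded, then for all $h,k\ge1$,
\[
\dim V_{\le hk^2}\ge\frac{d(h)^k}{hk^2+1}.
\]
\end{prop}
\begin{proof}
Put $d=d(h)$ and $D=d^k$. Choose homogeneous $a_1,\dots,a_d,b_1,\dots,b_d\in V_{\le h}$ such that the matrix $B=(\varphi_0(Y(a_i,1)b_j))$ is invertible. Let $M(q)$ be the $D\times D$ matrix of rational functions
\[
\varphi_0\bigl(Y(a_{i_1},u_1)\cdots Y(a_{i_k},u_k)\,q^H\,Y(b_{j_1},z_1)\cdots Y(b_{j_k},z_k)\vac\bigr).
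\]
A vacuum correlation function of homogeneous elements is homogeneous in the points, of degree minus the sum of the degrees of the elements.

Take $q=1$, $z_i=\rho\alpha_i$ and $u_i=z_i+1$ with distinct $\alpha_i$, and let $\rho\to\infty$. In the operator product expansion of each pair $u_i,z_i$, only the vacuum term survives. So $M(1)$ tends to $B^{\otimes k}$. We may therefore fix distinct nonzero values of the $u_i,z_j$ for which $\det M(q)$ is a nonzero rational function of $q$.

The poles of $\det M(q)$ in $\C^\times$ come from the $k^2$ factors $u_i-qz_j$. Their total order is at most $2hk^2D$. Near $q=0$ we have $M(q)=\sum_{n\ge0}M_nq^n$, where $M_n$ factors through $V_n$. Hence $\det M(q)$ vanishes at $0$ to order at least $(n+1)(D-\dim V_{\le n})$, for every $n$. By locality and homogeneity, the entries of $M(q)$ also equal
\[
\varphi_0\Bigl(\prod_rY(b_{j_r},z_r)\,q^{-H}\prod_rY(a_{i_r},u_r)\vac\Bigr),
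\]
so the same bound holds at $q=\infty$. Thus $(n+1)(D-\dim V_{\le n})\le hk^2D$. Take $n=hk^2$.
\end{proof}

\begin{cor}\label{limit}
Let $V$ be a simple self-contragredient vertex operator algebra of CFT type. Then
\[
\lim_{n\to\infty}\frac{\log\dim V_{\le n}}{\sqrt n}=\sup_{n\ge1}\frac{\log\dim V_{\le n}}{\sqrt n}\in[0,\infty].
\]
\end{cor}
\begin{proof}
Normalize the nondegenerate invariant form of $V$ by $(\vac,\vac)=1$. Then
\[
\varphi_0(Y(a,1)b)=\bigl(e^{L_1}(-1)^{L_0}a,\ e^{L_1}b\bigr).
\]
So $d(h)=\dim V_{\le h}$. Letting $k\to\infty$ in Proposition~\ref{fekete} shows that the lower limit of the sequence is at least its $h$-th term, for every $h$.
\end{proof}

\section{Changing the length of the circle}

In this section $V$ is positively graded, $C_2$-cofinite and rational. The formula $Y[a,x]=Y(e^{xH}a,e^x-1)$ defines a second vertex algebra structure on $V$, with translation operator $T+H$ \cite{Zh}. For a Laurent series $f(x)$ we write
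\[
a[f]b=\Res_xf(x)Y[a,x]b .
\]
Thus $a[f']b=-((T+H)a)[f]b$. For $a\in V_h$, put $o(a)=a_{(h-1)}$, and extend $o$ linearly. We recall three facts, whose proofs use the grading but no conformal vector.
\begin{enumerate}
\item[\textbf{(Z1)}] The Zhu algebra $A(V)$ is the quotient of $V$ by the span of all $a[e^x/(e^x-1)^2]b$. The commutator of the classes of $a$ and $b$ is the class of $a[1]b$, where $1$ is the constant series. The algebra $A(V)$ acts through $o$ on the degree zero part of any $\N$-graded module. Every $A(V)$-module arises in this way, and simple objects correspond to simple objects. See \cite{Zh}, and \cite[Section 2]{DSK} for vertex algebras with a grading only.
\item[\textbf{(Z2)}] A homogeneous complement of $C_2(V)$ in $\bigoplus_{n>0}V_n$ strongly generates $V$. An $\N$-graded module generated by its degree zero part is spanned by products of degree-raising modes of these generators, applied to that part \cite{KL}.
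\item[\textbf{(Z3)}] Let $\wp(x;g_2,g_3)=x^{-2}+g_2x^2/20+g_3x^4/28+\cdots$ be the Weierstrass series, whose coefficients lie in $\C[g_2,g_3]$. Let $M$ be an $\N$-graded module with finite-dimensional components. Then the formal trace $Z_M(a)=\sum_nq^n\tr_{M_n}o(a)$ vanishes on all $a[1]b$ and $a[\wp]b$, where $g_2=E_4(q)/12$ and $g_3=-E_6(q)/216$. This is \cite[Proposition 4.3.5]{Zh}, which is derived from the Jacobi identity and the cyclicity of the trace.
\end{enumerate}
Here $E_4,E_6$ have constant term $1$. At $q=0$ the series $\wp$ becomes $e^x/(e^x-1)^2+1/12$.

By (Z1) and our hypotheses, $A(V)$ is finite-dimensional and semisimple. Let $M^1,\dots,M^r$ be the simple $\N$-graded modules with nonzero degree zero part. By (Z2) their components are finite-dimensional. The module $V$ is one of them, since it is completely reducible and generated by the line $V_0$.

Put $\cO=\C[[\epsilon]]$, $\kappa=1+\epsilon$ and $\zeta=e^{\kappa x}$. Rational functions of $\zeta$ describe a cylinder of circumference $2\pi/\kappa$.

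\begin{prop}\label{lift}
There is an $\cO$-linear form $\varphi:V\otimes\cO\to\cO$, congruent to $\varphi_0$ modulo $\epsilon$, with the following property: $\varphi(a[f]b)=0$ for all $a,b\in V$ and all $f\in\cO[(\zeta-1)^{-1}]$ vanishing at $\zeta=0$ and $\zeta=\infty$.
\end{prop}
\begin{proof}
Treat $g_2,g_3$ as independent variables. Let $\mathcal H$ be the quotient of $V[g_2,g_3]$ by the $\C[g_2,g_3]$-span of all $a[1]b$ and $a[\wp]b$. For homogeneous $a,b$, the element $a[\wp]b$ is $a_{(-2)}b$ plus terms of lower degree in $V$. So $\mathcal H$ is finitely generated, by $C_2$-cofiniteness. By (Z1), its fibre at the point $P=(1/12,-1/216)$ is $A(V)/[A(V),A(V)]$, which has dimension $r$.

Choose $v_1,\dots,v_r\in V$ with $\tr_{M^i_0}o(v_j)=\delta_{ij}$. They generate the localization $\mathcal H_P$, by Nakayama's lemma. By (Z3), the traces $Z_{M^i}$ define $\C[g_2,g_3]$-linear maps $\mathcal H\to\C[[q]]$. The matrix $(Z_{M^i}(v_j))$ is the identity modulo $q$, hence invertible. The map $\C[g_2,g_3]\to\C[[q]]$ is injective, because $E_4$ and $E_6$ are algebraically independent. It follows that the $v_j$ are linearly independent over $\C[g_2,g_3]$. Thus $\mathcal H_P$ is free.

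The form $\varphi_0$ is the character of $A(V)$ on $V_0$, so it is a linear form on the fibre of $\mathcal H$ at $P$. Lift it to $\mathcal H_P$, and substitute $g_2=\kappa^4/12$ and $g_3=-\kappa^6/216$. This gives $\varphi$. Under the substitution, $\wp$ becomes $\kappa^2(\zeta/(\zeta-1)^2+1/12)$. So $\varphi$ kills $a[f]b$ when $f$ is $\zeta/(\zeta-1)^2$ or one of its derivatives in $x$. These have poles of orders $2,3,\dots$ at $\zeta=1$, with invertible leading coefficients. They therefore span the functions in the statement.
\end{proof}

We now turn $\varphi$ into a deformation of the vacuum module. Let $W$ be a vector space, and let $a\mapsto\mathbf Y(a,w)\in\Hom(W,W((w))[\log w])$ be linear. We say that $\mathbf Y$ satisfies the \emph{module identities} if $\mathbf Y(\vac,w)=\operatorname{id}$ and, for all $a,b$ and all large $K$,
\begin{equation}\label{module}
\begin{aligned}
(w_1-w)^K\,\mathbf Y(a,w_1)\mathbf Y(b,w)&=(w_1-w)^K\,\mathbf Y(b,w)\mathbf Y(a,w_1),\\
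\bigl((w_1-w)^K\,\mathbf Y(a,w_1)\mathbf Y(b,w)\bigr)\big|_{w_1=w+z}&=z^K\,\mathbf Y(Y(a,z)b,w).
\end{aligned}
\end{equation}
Powers and logarithms of $w+z$ are expanded in nonnegative powers of $z$. The first identity makes the substitution in the second legitimate. When no logarithms occur, these conditions say that $W$ is a $V$-module.

\begin{prop}\label{deform}
There are fields $Y_1(a,w)$ on $V$, linear in $a$, with $[H,Y_1(a,w)]=(w\partial_w+h)Y_1(a,w)$ for $a\in V_h$, such that
\[
Y(a,w)+\epsilon\bigl(Y_1(a,w)+\log w\,[H,Y(a,w)]\bigr)
\]
satisfies the module identities on $V\otimes\C[\epsilon]/(\epsilon^2)$.
\end{prop}
\begin{proof}
The first step adapts Li's regular representations and $\phi$-coordinated modules \cite{Li2,Li3}.

\emph{Step 1: fields on the cylinder.} Let $\mathcal N$ be the space of $\cO$-linear forms $\psi:V\otimes\cO\to\cO$ with the following property. For each $a\in V$ there is $n\geq0$ such that, for all $c\in V$, the series $\psi(Y[a,x]c)$ is the expansion at $x=0$ of an element of $\cO[\zeta^{\pm1},(\zeta-1)^{-1}]$ with poles of order at most $n$ at $\zeta=0$ and $\zeta=\infty$. Define
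\[
X(a,\zeta)\psi=\sum_{m\in\Z}(a_m\psi)\,\zeta^{-m}
\]
by letting its value at $c$ be the expansion of that element at $\zeta=0$.

Let $\psi\in\mathcal N$ and $\eta=e^{\kappa y}$. Take $n$ valid for both $a$ and $b$, take $K$ at least the order of locality of $a$ and $b$, and take $K'$ large. The series
\[
(\zeta\eta)^n(\zeta-\eta)^K(\zeta-1)^{K'}(\eta-1)^{K'}\,\psi(Y[a,x]Y[b,y]c)
\]
lies in $\cO[[\zeta-1,\eta-1]]$, and it is unchanged when the two fields are interchanged. By the definition of $\mathcal N$, it is a polynomial of degree at most $2n+K+K'$ in each of $\zeta$ and $\eta$. So $\psi(Y[a,x]Y[b,y]c)$ is an expansion of a rational function of $\zeta,\eta$.

Expand this function at $\eta=0$. Each coefficient has poles at $\zeta=0,\infty$ of order bounded independently of $c$, so $b_m\psi\in\mathcal N$. Expanding next at $\zeta=0$ gives the value of $X(a,\zeta)X(b,\eta)\psi$ at $c$. Locality and associativity of $Y[\ ,\ ]$ now yield
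\begin{equation}\label{cylinder}
\begin{aligned}
(\zeta-\eta)^KX(a,\zeta)X(b,\eta)&=(\zeta-\eta)^KX(b,\eta)X(a,\zeta),\\
\bigl((\zeta-\eta)^KX(a,\zeta)X(b,\eta)\bigr)\big|_{\zeta=e^{\kappa x}\eta}&=(e^{\kappa x}\eta-\eta)^KX(Y[a,x]b,\eta).
\end{aligned}
\end{equation}
Also $X(\vac,\zeta)=\operatorname{id}$.

\emph{Step 2: the module generated by $\varphi$.} We have $dx=d\zeta/(\kappa\zeta)$. So Proposition~\ref{lift} says that $\varphi(Y[a,x]c)$ has zero residue against $(\zeta-1)^{-j}d\zeta$ for every $j\ge2$. It is therefore a polynomial in $(\zeta-1)^{-1}$. Hence $\varphi\in\mathcal N$, and $a_m\varphi=0$ for $m>0$. Taking $c=\vac$ also shows that $\varphi\circ(T+H)=0$.

Let $M\subset\mathcal N$ be the $\cO$-span of all products of modes applied to $\varphi$. It is torsion-free over $\cO$. Put
\[
M_d=\{\psi\in M:\psi\circ(T+H)=-\kappa d\,\psi\}.
\]
Translation covariance of $Y[\ ,\ ]$ gives $a_mM_d\subset M_{d-m}$. Since $\varphi\in M_0$, we get $M=\bigoplus_{d\in\Z}M_d$.

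On $M/\epsilon^2M$ define, for $a\in V_h$,
\begin{equation}\label{boldY}
\mathbf Y(a,w)=w^{-h}X(a,w^\kappa)=\sum_ma_m\,w^{-m-h}(1-\epsilon m\log w).
\end{equation}
Modulo $\epsilon^2$, the polynomial $(w_1-w)^{K+1}$ is a multiple of $(w_1^\kappa-w^\kappa)^K$. The substitution $w_1=e^xw$ is the substitution $w_1=w+z$ with $z=(e^x-1)w$. So \eqref{cylinder} and the definition of $Y[a,x]$ show that $\mathbf Y$ satisfies \eqref{module}.

In particular, $\bar M=M/\epsilon M$ is a $\Z$-graded $V$-module. It is generated by a vector of degree zero which is killed by all degree-lowering modes. By \eqref{comm}, it is $\N$-graded.

\emph{Step 3: splitting off the vacuum.} Let $\mathcal N_0$ be the $V$-module defined like $\mathcal N$, but with $\epsilon=0$. Reduction modulo $\epsilon$ maps $\bar M$ onto the submodule of $\mathcal N_0$ generated by $\varphi_0$.

For $v\in V$, put $\psi_v(c)=\varphi_0(Y(c,1)v)$. If $a\in V_h$, then $\psi_v(Y[a,x]c)$ is the expansion at $\zeta=1$ of the rational function $\zeta^h\varphi_0(Y(a,\zeta)Y(c,1)v)$. Its expansion at $\zeta=0$ is $\zeta^h\psi_{Y(a,\zeta)v}(c)$, and its poles at $0$ and $\infty$ have order bounded independently of $c$. So $v\mapsto\psi_v$ is a module map $V\to\mathcal N_0$, with $\psi_\vac=\varphi_0$. It respects degrees, and it is injective because the graded module $V$ is simple.

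Thus $V$ is a graded quotient of $\bar M$. By rationality it is a graded direct summand. Since $M$ is torsion-free, we can identify $M/\epsilon^2M$ with $\bar M\otimes\C[\epsilon]/(\epsilon^2)$, preserving degrees. The coefficient of $\epsilon$ in \eqref{module} is a linear condition on the coefficient of $\epsilon$ in $\mathbf Y$. This condition is preserved when we compose with the module maps $V\to\bar M$ and $\bar M\to V$. By \eqref{boldY} and $[H,a_m]=-ma_m$, the resulting coefficient has the stated form.
\end{proof}

\section{Existence of the Virasoro field}

\begin{thm}\label{noether}
Every positively graded, $C_2$-cofinite, rational vertex algebra has a conformal vector.
\end{thm}
\begin{proof}
Call $D(a,w)\in\Hom(V,V((w))[\log w])$ a \emph{cocycle} if $Y+\epsilon D$ satisfies the module identities modulo $\epsilon^2$. Put
\[
\nabla=\partial_w-\operatorname{ad}T,
\]
so that $\nabla Y=0$. Applying $\partial_{w_1}+\partial_w-\operatorname{ad}T$ to the identities \eqref{module} shows that $\nabla$ takes cocycles to cocycles.

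By Proposition~\ref{deform}, $D=Y_1+\log w\,[H,Y]$ is a cocycle. From $[H,T]=T$ we get $\nabla[H,Y]=\partial_wY$, and clearly $\nabla\partial_wY=0$. Hence the cocycle $E=\nabla^2D$ contains no logarithm. For $a\in V_h$ it equals
\begin{equation}\label{E}
E(a,w)=\nabla^2Y_1(a,w)+w^{-1}\partial_wY(a,w)-hw^{-2}Y(a,w).
\end{equation}
So $Y+\epsilon E$ makes $V\oplus\epsilon V$ into a $V$-module, which is an extension of $V$ by itself. Since $[H,E(a,w)]=(w\partial_w+h+2)E(a,w)$, this module is $\N$-graded if we place $V_n$ in degree $n+2$ and $\epsilon V_n$ in degree $n$. By rationality, the extension has a graded splitting $v\mapsto v+\epsilon Qv$. The operator $Q$ raises degrees by $2$, and
\[
E(a,w)=[Q,Y(a,w)].
\]

Put $\omega=Q\vac\in V_2$. Apply both sides of the last identity to $\vac$ and multiply by $e^{-wT}$. On the left use \eqref{E}, $T\vac=0$ and $Y(a,w)\vac=e^{wT}a$. On the right use skew-commutativity. The result is
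\[
\partial_w^2\bigl(e^{-wT}Y_1(a,w)\vac\bigr)+w^{-1}Ta-hw^{-2}a=e^{-wT}Qe^{wT}a-Y(\omega,-w)a .
\]
The second derivative of a Laurent series has no term in $w^{-1}$ or $w^{-2}$, and the first term on the right is a power series. Comparing these two coefficients gives
\[
\omega_{(0)}a=Ta,\qquad\omega_{(1)}a=ha .
\]

It remains to check the Virasoro relations. We have $\omega_{(0)}\omega=T\omega$ and $\omega_{(1)}\omega=2\omega$. The grading gives $\omega_{(3)}\omega\in\C\vac$, and $\omega_{(n)}\omega=0$ for $n\ge4$. Finally, skew-commutativity gives $2\,\omega_{(2)}\omega=T(\omega_{(3)}\omega)=0$.
\end{proof}

\begin{cor}\label{leeyang}
If $V\ne\C\vac$ is positively graded, $C_2$-cofinite and rational, then
\[
\liminf_{n\to\infty}\frac{\log\dim V_{\le n}}{\sqrt n}\ge\frac{2\pi}{\sqrt{15}} .
\]
Equality holds for the simple Virasoro vertex algebra of central charge $-22/5$.
\end{cor}
\begin{proof}
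The conformal vector is nonzero, because $H\ne0$. So it generates either a universal Virasoro vertex algebra or a minimal model of type $(p,q)$ with $pq\ge10$; see \cite{W}. For these algebras the limit is $2\pi\sqrt{g/6}$, with $g=1$ and $g=1-6/(pq)$ respectively \cite{KW}. The least value is $g=2/5$, attained for $(p,q)=(2,5)$.
\end{proof}

\begin{rem}
Theorem~\ref{noether} fails without rationality. The commutative differential algebra generated by one element $x$ of degree one, with the relation $x^2=0$, is $C_2$-cofinite and has no conformal vector.

Simplicity and strong finite generation are not enough either. Consider the simple graded affine vertex algebra of a simple Lie algebra $\mathfrak g$ at the critical level $k=-h^\vee$. There the Sugawara vector $\sum_iJ^i_{(-1)}J^i$ vanishes. For a conformal vector the currents would be primary, since $\mathfrak g=[\mathfrak g,\mathfrak g]$. Then $L_2$ would send the Sugawara vector to $k\dim\mathfrak g\cdot\vac\neq0$.
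\end{rem}

\begin{rem}
The constant in Theorem~\ref{gap} depends on $V$ and on $S$. For a simple positively graded $V\neq\C\vac$ the grading fixes a scale, and Theorem~\ref{gap} shows that the lower limit in Corollary~\ref{leeyang} is positive. We do not know whether it is at least $2\pi/\sqrt{15}$ in this generality.
\end{rem}

\end{document}
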